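\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\UU{\mathbb{U}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cI{\mathcal{I}}
\newcommand\cO{\mathcal{O}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\fD{\mathfrak{D}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\sA{\mathsf{A}}
\newcommand\sF{\mathsf{F}}
\newcommand\sI{\mathsf{I}}
\newcommand\sN{\mathsf{N}}
\newcommand\sQ{\mathsf{Q}}
\newcommand\sS{\mathsf{S}}
\newcommand\var{\mathrm{var}}
\newcommand\NL{\mathrm{NL}}
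\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Special surfaces in $\PP^3$ and irreducibility of Noether--Lefschetz loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the components of the Noether--Lefschetz locus of degree $d$ surfaces in $\PP^3$, outside a fixed proper closed subset. For every $d\geq4$ there is exactly one component for each admissible rank two lattice of large discriminant.
\end{abstract}

\maketitle

\section{Introduction}

Let $U_d$ be the space of smooth complex surfaces of degree $d\geq4$ in $\PP^3$, and put $p=\binom{d-1}{3}$. The surfaces of Picard number at least two form the Noether--Lefschetz locus. It has countably many components, each of codimension at most $p$, and those of codimension exactly $p$ are dense \cite{CHM88}. A basic problem is to list these components.

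For quartic surfaces, and for cubic fourfolds by the work of Hassett \cite{Has00}, the list comes from the Torelli theorem: there is one irreducible divisor for each admissible lattice of rank two. This is why the modular forms of Maulik--Pandharipande \cite{MP13} and Li--Zhang \cite{LZ13} determine the degrees of individual components. For $d\geq5$ the image of the period map has large codimension, and a locus defined by a lattice could have many components. Voisin \cite{Vo91} found degrees with infinitely many components of codimension less than $p$. Baldi, Klingler and Ullmo \cite{BKU2} proved that all components outside a proper closed subset have codimension $p$ and generic Picard number two, and Adhihetty \cite{Ad} showed that there are only finitely many exceptions for $d=5,6$. As far as we know, the number of remaining components with a given Picard lattice has not been determined for any $d\geq5$.

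Let $h$ be the hyperplane class. We call $X\in U_d$ {\it special} of type $(e,\Delta)$ if $\Pic(X)$ contains a saturated rank two sublattice $\ZZ h\oplus\ZZ L$ with
$$L\cdot h=e,\qquad e^2-dL^2=\Delta .$$
One may assume $0\leq e\leq d/2$, and adjunction gives $\Delta\equiv e^2-d^2e \bmod 2d$. Let $\NL_{e,\Delta}\subset U_d$ be the locus of such surfaces. Our main result is:

\begin{theorem}\label{thm:main}
For every $d\geq4$ there is a proper Zariski closed subset $B\subset U_d$, defined over $\QQ$, such that each $\NL_{e,\Delta}\setminus B$ is empty or irreducible of codimension $\binom{d-1}{3}$. It is nonempty for all sufficiently large $\Delta\equiv e^2-d^2e \bmod 2d$.
\end{theorem}

Thus the components outside $B$ are classified by their generic Picard lattice with its polarization, and all of them are defined over $\QQ$. The set $B$ is needed for $d\geq5$, since the surfaces containing two coplanar lines lie in infinitely many $\NL_{e,\Delta}$. Our proof does not make $B$ effective.

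The proof is an induction on $d$. We show that every component outside $B$ degenerates, in a controlled way, to the union of a plane and a special surface of degree $d-1$. This is the degeneration of Griffiths and Harris \cite{GH85}, which was used in \cite{CHM88} to construct components. To reach it, the class $L$ must be orthogonal to all the vanishing cycles of the degeneration. We arrange this by adding classes of nodes to $L$ and compensating at a point of type $E_6$. Looijenga's Torelli theorem for triangle singularities \cite{Lo84} shows that this operation does not leave the component.

The overall plan, including the dimension count in Lemma \ref{lem:codim}, is modelled on Harris' solution of the Severi problem \cite{Ha86}. The K3 surfaces that split off at triangle singularities are those of \cite{GPSZ}. The auxiliary polynomial in \S3 is of the kind used in algebraicity criteria for foliations \cite{Bo01}, and the resulting estimate is an analogue of the gcd bounds of \cite{CZ08}.

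\subsection*{Outline of paper} Section 2 introduces the families of surfaces that we use. In section 3 we prove that almost all components specialize to general members of these families. Section 4 explains how to change a class without leaving its component. The last section treats the reducible surfaces and completes the induction.

\section{Special surfaces and their degenerations}

In this section we fix notation and describe some families of singular surfaces. Closed sets are Zariski closed, and root lattices are negative definite.

\subsection{Pairs and leaves}\label{sec:pairs}
Let $X$ be a surface of degree $d$ with at worst ADE singularities. Its cohomology will mean that of its minimal resolution. Let $V=h^\perp\subset H^2(X,\ZZ)$, so that $V^\vee=H^2(X,\ZZ)/\ZZ h$. A {\it pair} $(X,v)$ consists of such a surface and a nonzero Hodge class $v\in V^\vee$. The class has a degree in $\ZZ/d$ and a norm $|v|^2=-v^2$. A {\it component} over an equisingular family $\sF$ is an irreducible component of the space of pairs with $X\in\sF$. We say that it is contained in a subset of $\sF$ if its image is. We will deduce Theorem \ref{thm:main} from:

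\begin{theorem}\label{thm:pairs}
There is a proper closed subset $B\subset U_d$ with the following property. Two components over $U_d$ which are not contained in $B$ coincide if their classes are primitive and have the same degree and norm.
\end{theorem}

For $d=4$ this follows from the Torelli theorem and Eichler's criterion (see \S\ref{sec:moves}). From now on $d\geq5$.

A pair is {\it regular} in $\sF$ if the derivative $\bar\nabla v:T_X\sF\to H^{0,2}$ is surjective. If some complex vector $v\in F^1$ has this property, then regular pairs of any given degree are dense in $\sF$, by Green's argument \cite[\S5.3]{Vo03}.

Suppose that a larger family unfolds some singular points of $X$ versally and keeps the others. Simultaneous resolution gives a smooth finite cover of its germ at $X$. For a pair regular in $\sF$, the locus in this cover where $v$ stays a Hodge class is smooth of codimension $p$ and transversal to $\sF$. We call it the {\it leaf} of the pair. It determines a unique component over the larger family.

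\begin{lemma}\label{lem:slice}
Let $M'\subset M$ be smooth irreducible varieties and $B\subset M$ a proper closed subset. Outside a proper closed subset of $M'$, no smooth germ transversal to $M'$ is contained in $B$.
\end{lemma}
\begin{proof}
Take a nonzero function vanishing on $B$. Its leading form along $M'$ is nonzero on a general fibre of the normal bundle.
\end{proof}

\subsection{Some families}\label{sec:families}
We use coordinates $[x:y:z:w]$ and put $w=1$. Let $o$ be the origin and $T=\{xyzw\neq0\}$. Let $\sS$ be the space of polynomials $f(x,y,z)$ of degree at most $d$. The {\it interior} monomials are those of degree less than $d$ which are divisible by $xyz$. They span a space $\sI$ of dimension $p$, and the holomorphic two-forms are
\begin{equation}\label{eq:forms}
\omega_G=\Res\frac{G}{f}\,\frac{dx\,dy\,dz}{xyz},\qquad G\in\sI .
\end{equation}
We will use the following families.
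\begin{enumerate}
\item $\sS_E$ is spanned by the $x^iy^jz^k$ with $\frac i2+\frac j3+\frac k4\geq1$. Its general member has an $E_6$ point at $o$ and is smooth elsewhere.
\item $\sS_N\subset\sS_E$ consists of the surfaces which are singular at $(1,0,0)$.
\item $\sS_L$ consists of the $f\in\sS_E$ together with a factorization $\ell_1\cdots\ell_d$ of the degree $d$ part into linear forms. These surfaces contain $d$ lines in the plane $w=0$, also denoted by $\ell_i$.
\item $\sS_{ij}\subset\sS_L$ is given by $\ell_i=\ell_j=z$. Its general member has $d-1$ nodes on the line $z=w=0$, and $\sS_E$ smooths them independently.
\end{enumerate}
Let $\sN\subset\sS_E$ be the irreducible hypersurface whose general member has a node away from $o$. The connected group of projective transformations preserving $\sS_E$ moves a general point to $(1,0,0)$. So the translates of $\sS_N$ are dense in $\sN$. Components are invariant under this group, and we take all exceptional closed subsets of $\sS_E$ and $\sN$ to be invariant too.

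Next, give $x,y,z$ positive weights and write $f=f_-+f_0+f_+$, according to whether the weight of a monomial is less than, equal to, or greater than a number $\mu$. Let $f_\epsilon$ be obtained by multiplying each monomial of weight $\mu-k<\mu$ by $\epsilon^k$. After a weighted blow-up, the surface $f_\epsilon=0$ degenerates at $\epsilon=0$ to the union of
$$X^-=\{f_-+f_0=0\}\qquad\text{and}\qquad X^+=\{f_0+f_+=0\},$$
where $X^-$ is compactified in weighted projective space and $X^+$ is blown up at $o$. We need two such {\it splittings}:
\begin{itemize}
\item[(I)] weights $(6,8,9)$ and $\mu=24$, so that $f_0$ is a combination of $x^4,y^3,xz^2$;
\item[(II)] weights $(d-1,d-2,d-2)$ and $\mu=(d-1)(d-2)$, so that $f_0$ is the sum of a multiple of $x^{d-2}$ and a form of degree $d-1$ in $y,z$.
\end{itemize}
In both cases a general $f_0$ has an isolated singularity whose link is a rational homology sphere. So $V_\QQ=V^-\perp V^+$, where $V^-$ is spanned by the Milnor lattice. As long as the other singularities are ADE, the variation of Hodge structure extends over $\epsilon=0$ after simultaneous resolution. There it is the direct sum of Hodge structures on $V^-$ and $V^+$ which depend only on $X^-$ and $X^+$ respectively \cite{St77}. We therefore speak of pairs and leaves at $\epsilon=0$ as well.

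Apply (I) to $\sS_N$, placing the node of $f_\epsilon$ at $(\epsilon^6,0,0)$. This condition determines the coefficients of $x^2,x^3,x^2y,x^2z$ and leaves the others free. Apply (II) to $\sS_L$. We denote the resulting spaces of $(\epsilon,f)$ by $\tilde\sS_N$ and $\tilde\sS_L$, and their divisors $\epsilon=0$ by $\sS_N^0$ and $\sS_L^0$. We shall consider the specializations
\begin{equation}\label{eq:arrows}
\begin{gathered}
\sS\leadsto\sS_E,\qquad \sS\leadsto\sS_{ij},\qquad \sS_E\leadsto\sS_N,\qquad \sS_E\leadsto\sS_L,\\
\sS_L\leadsto\sS_{ij},\qquad \tilde\sS_N\leadsto\sS_N^0,\qquad \tilde\sS_L\leadsto\sS_L^0 .
\end{gathered}
\end{equation}
Each of these families is a product $\sA\times\sI$, because no condition involves the interior coefficients. We call $(X,v)$ {\it transverse} if $\bar\nabla v:\sI\to H^{0,2}$ is bijective. A transverse pair is regular.

\subsection{Monodromy}

\begin{lemma}\label{lem:mono}
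Suppose that a linear system on $\PP^3$ embeds a dense open set $U$, and that a resolution $\tilde X$ of its general member has $p_g>0$. Let $V_\var\subset H^2(\tilde X,\QQ)$ be the orthogonal complement of $h$ and of the curves lying outside $U$. Then $V_\var$ is spanned by vanishing cycles of nodes in $U$, and the monodromy is Zariski dense in $O(V_\var)$.
\end{lemma}
\begin{proof}
Let $M$ be the image of $\PP^3$ and $X_M\subset M$ the corresponding hyperplane section. By the decomposition theorem, $H^2(\tilde X)$ is the sum of $IH^2(X_M)$ and classes of contracted curves. The group $IH^2(M)$ is spanned by $h$ and exceptional divisors. Its complement in $IH^2(X_M)$ is an absolutely irreducible local system, by the theory of the Radon transform \cite{Br86}, and hence equals $V_\var$. Since $p_g>0$, the dual variety of $M$ is a hypersurface, and its vanishing cycles span $V_\var$. The form on $V_\var$ is indefinite, so the monodromy is infinite. It is then dense by \cite[\S4.4]{De80}.
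\end{proof}

For $\sS_E$ we get $V_\var=E_6^\perp\subset V_\QQ$. For $\sS_L$ we apply the lemma to the subsystem in which the lines are fixed.

Let $\sF$ be one of $\sS,\sS_E,\sS_N,\sS_L$, and let $Y$ be the total space of the Hodge bundle $F^1$ of $V_\var$ over a dense open subset of $\sF$. We only consider components on which the projection $v_\var$ is nonzero. A component, together with a nonzero multiple of $v_\var$, is a flat algebraic subvariety of $Y$. A sequence of subvarieties of $Y$ is {\it generic} if every proper closed subset contains only finitely many of them. Generic sequences for $\sS_N$ and $\sS_L$ pull back to generic sequences for $\tilde\sS_N$ and $\tilde\sS_L$.

\begin{lemma}\label{lem:generic}
Assume that the period map of $\sF$ has rank greater than $p$. There is a proper closed subset $B_0\subset\sF$ such that every component not contained in $B_0$ has codimension $p$ and connected algebraic monodromy group $SO(v_\var^\perp)$. A sequence of such components with distinct images is generic, provided the chosen multiples of $v_\var$ have distinct squares.
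\end{lemma}
\begin{proof}
When the adjoint Mumford--Tate group is simple, the atypical special subvarieties of positive period dimension are not Zariski dense \cite[Theorem 3.1]{BKU1}. Let $B_0$ contain them, as well as the locus where the period map drops rank. A component outside $B_0$ has codimension at most $p$, hence positive period dimension. It is therefore typical. This means that its codimension equals that of its Mumford--Tate domain, which is at least $p$. Equality forces this domain to be the whole period domain of $v_\var^\perp$. The connected monodromy group is a nontrivial normal subgroup of $SO(v_\var^\perp)$ by \cite{An92}, so it is the whole group.

Let $M\subset Y$ be an irreducible subvariety in which infinitely many terms $W_i$ of the sequence are dense. Flat coordinates give local maps $M\to V_\var\otimes\CC$, of constant rank on a dense open set. Along $W_i$ the image of the differential is flat, hence invariant under $SO(v_\var^\perp)$. It is not contained in $v_\var^\perp$, because the squares are distinct. It is not $\CC v_\var$, because $M$ does not lie over a single component. So the differential is surjective, and $\dim M\geq\dim W_i+\dim V_\var=\dim Y$.
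\end{proof}

\subsection{Loss of geometric genus}

\begin{lemma}\label{lem:codim}
Let $\sA'\times\sI$ be the target of an arrow in \eqref{eq:arrows}, and let $a\in\sA'$ be general. If $\Sigma$ is a proper irreducible subvariety of $\{a\}\times\sI$, then $\dim\Sigma$ is less than the sum of the geometric genera of the irreducible components of its general member.
\end{lemma}
\begin{proof}
No interior monomial has weight $\mu$. So for a splitting we can treat $X^-$ and $X^+$ separately, writing $\sI$ for the span of the interior monomials of the piece at hand. In $\sS_N^0$ the equation of $X^-$ is $\alpha x^2(x-1)^2+\alpha'y^3+xQ(y,z)$, with $Q$ quadratic and $\alpha\alpha'Q(0,1)\neq0$. Completing the square in $z$, one sees that its singularities away from $o$ are of type $A$.

In all other cases, the sections by the coordinate planes do not depend on the interior coefficients. The section by $x=0$ is smooth away from $o$. Every point outside $T$, other than $o$, is a smooth point or a node of one of these sections. Hence all singularities are isolated, and those outside $T\cup\{o\}$ are of type $A$. The type of the singularity at $o$ is fixed. Thus $\omega_G$ is holomorphic on a resolution as soon as $G$ lies in the adjoint ideal $\fa$ of the singular points in $T$. Let $q(f)$ be the dimension of the image of $\sI$ in $\cO/\fa$. It suffices to show that, in the whole family, the locus where $q(f)=q>0$ has codimension greater than $q$.

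Let $f$ be a general point of a component of this locus which dominates $\sA'$. Let $\rho:\tilde X\to X$ be the minimal resolution of the singular points in $T$, and let $Z$ be the divisorial part of the pullback of their maximal ideals. Dividing by $\Res(dx\,dy\,dz/f)$ identifies $\rho_*K$ with $\fa$ and $\rho_*K(-Z)$ with an ideal $\fb\subset\fa$. Both $K$ and $-Z$ are $\rho$-nef. So $R^1\rho_*K(-Z)=0$, and
$$\dim\fa/\fb=h^0(K|_Z)\geq\tfrac12(K\cdot Z-Z^2)>0 .$$
The forms $dx\wedge dy$, $dx\wedge dz$ and $dy\wedge dz$ vanish along $Z$, so $\fb$ contains the partial derivatives of $f$. Near $f$ the locus admits a simultaneous resolution. Differentiating $f\circ\rho=0$ shows that its tangent vectors lie in $\fb$.

We now choose a set of monomials $m$ such that the family is invariant under translation by each $m\sI$:
$$\begin{array}{ll}
x,\ y,\ z & \text{for $\sS_E$, $\sS_N$, and $X^+$ in $\sS_N^0$;}\\
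x/y,\ x/z,\ x/(yz) & \text{for $\sS_L$, $\sS_{ij}$, and $X^-$ in $\sS_L^0$;}\\
y/x,\ z/x & \text{for $X^+$ in $\sS_L^0$.}
\end{array}$$
These monomials and their inverses generate $\cO/\fb$. In the last case this holds because $f=\alpha x^{d-2}+b+c$, with $b,c$ homogeneous of degrees $d-1,d$, and Euler's formula gives $2\alpha x^{d-2}+b\in\fb$.

Suppose that the codimension is at most $q$. Then the image of $\sI+\sum m\sI$ in $\cO/\fb$ has dimension at most $q$. So it equals the image of $\sI$, which is therefore an ideal. This ideal contains a unit. Hence $\dim\cO/\fb\leq q\leq\dim\cO/\fa$, a contradiction.
\end{proof}

\section{Specialization of components}

In this section we show that almost every component reaches a general point of each family in \eqref{eq:arrows}. The main tool is an intersection estimate for flat curves.

\subsection{An intersection estimate}\label{sec:estimate}
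Let $\bar\Sigma$ be a smooth projective variety with a simple normal crossing divisor $D=\sum D_j$. Consider a polarized variation of Hodge structure of weight two on $\bar\Sigma\setminus D$, with unipotent local monodromies $\exp N_j$. Let $\cV$ denote Deligne's extension and its total space, and let $Y\subset\cV$ be the total space of $F^1$. Assume that $\bar\nabla v$ is surjective for general $v\in Y$.

Let $Z_i$ be a generic sequence of flat algebraic curves in $Y$. A single-valued flat section over a punctured disc extends to Deligne's extension, so these curves are complete. Their degrees are taken with respect to an ample class on $\bar\Sigma$. A fixed rational function on $Y$ has degree $O(\deg Z_i)$ on $Z_i$.

\begin{definition*}
A closed subset $E\subset Y$ is {\it negligible} if the sum of $\ord\cI_E$ over all places of $Z_i$ is $o(\deg Z_i)$. Suppose that $E$ is irreducible. Let $\UU$ be the space of single-valued flat sections near the image in $\bar\Sigma$ of a general point of $E$. Pairing with $\UU$ defines a local submersion $\pi:\cV\to\UU^\vee$. We call $E$ {\it thin} if $\pi|_E$ is not a submersion.
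\end{definition*}

\begin{proposition}\label{prop:thin}
If $E$ is thin and all its proper closed subsets are negligible, then $E$ is negligible.
\end{proposition}
\begin{proof}
Let $v$ be the tautological section over $\cV$, and put $\cU=\UU\otimes\cO$. The one-forms $\langle\sigma,\nabla v\rangle$, for $\sigma\in\cU$, have no poles and cut out the fibres of $\pi$. Near a general point of $E$, the set $\fD=\pi^{-1}\pi(E)$ is a submanifold of dimension less than $\nu=\dim\cV$.

\smallskip\noindent{\it Step 1: an auxiliary polynomial.}
Choose an affine open set $U\subset\cV$ meeting $E$, with \'etale coordinates $(s,t)$ such that $E\cap U=\{t=0\}$. Filter $\cO(U)$ and $\cO(E\cap U)$ by the degree in fixed generators. Call a series in $\cO(E\cap U)[[t]]$ {\it tame} if its coefficients of order $j$ have degree $O(j+1)$. Regular functions are tame, by Taylor's formula.

After shrinking $U$, the bundle $\cU$ has a tame frame. Indeed, take a frame of $\bigcap\ker N_j$ on the stratum of $D$ below $E$, and extend it to be flat in the normal directions. The Frobenius recursion for this extension only inverts the operators $k+N_j$ with $k\geq1$, so each step raises the degree by a bounded amount. Consequently there are tame vector fields $\xi_1,\dots,\xi_c$, tangent to the fibres of $\pi$, which frame $T\fD/TE$ along $E\cap U$.

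A series $P$ lies in $\cI_\fD+\cI_E^m$ if and only if $\xi^\alpha P$ vanishes on $E$ for all $|\alpha|<m$. If $P\in\cO(U)$ has degree at most $m$, these restrictions have degree $O(m)$. This gives $O(m^{c+\dim E})=O(m^{\nu-1})$ linear conditions. So there is a nonzero $P\in\cI_\fD+\cI_E^{2m}$ of degree $k=o(m)$. Its multiplicity along $Y$ is $O(k)$. The flat vector fields preserve $\cI_\fD$ and generically span the normal bundle of $Y$. Differentiating $O(k)$ times, we obtain
\begin{equation}\label{eq:aux}
P\in\cI_\fD+\cI_E^m,\qquad \deg P=o(m),\qquad P|_Y\neq0 .
\end{equation}

\smallskip\noindent{\it Step 2: its order at a place.}
Fix $m$. Let $\varphi$ be a column of formal coordinates generating $\cI_\fD$. Since $\fD$ is a union of fibres of $\pi$, we can write
$$d\varphi=\beta\varphi+\langle\sigma,\nabla v\rangle ,$$
where $\beta$ is a matrix of one-forms and $\sigma$ is a column of independent sections of $\cU$. Taking the exterior derivative gives $\langle(\nabla\sigma-\beta\sigma)\wedge\nabla v\rangle\equiv0$ modulo $\cI_\fD$. By Cartan's lemma, $\nabla\sigma-\beta\sigma$ is a linear function of $\nabla v$ modulo $\cI_\fD$. Truncate these series modulo $\cI_E^{m+1}$. Shrink $U$ so that the truncations are regular and a maximal minor of $\sigma$ is a unit.

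Consider a place of $Z_i$ with uniformizer $\tau$, and put $\theta=\tau\,d/d\tau$. Let $e>0$ be the order of $\cI_E$ there, and $e'$ the order of the divisor $\cV\setminus U$. Assume that $e'\leq\eta e$, where $\eta>0$ is small in terms of $m$. Since $\nabla v=0$ on $Z_i$, there is a constant $C=C(m)$ such that
$$\ord(\theta\varphi-\beta(\theta)\varphi)\geq me-Ce',\qquad \ord(\nabla_\theta\sigma-\beta(\theta)\sigma)\geq e-Ce' .$$
Multiply $\varphi$ and $\sigma$ by a matrix over $\CC((\tau))$ so that $\sigma$ becomes part of a basis of $\cV\otimes\CC[[\tau]]$. This matrix and its inverse have poles of order $O(e')$. So the two inequalities persist, with a new matrix $\beta'$ in place of $\beta(\theta)$ and a larger $C$.

The second inequality shows that $\beta'$ has no pole and that $\beta'(0)$ is a restriction of the residue of $\nabla$. Hence $\beta'(0)$ is nilpotent. As $\ord\varphi>0$, we get $\ord(\theta\varphi-\beta'\varphi)=\ord\varphi$. Therefore $\ord\varphi\geq me-Ce'$, and \eqref{eq:aux} gives $\ord P\geq me/2$.

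\smallskip\noindent{\it Step 3: conclusion.}
The places with $e'>\eta e$ contribute $o(\deg Z_i)$ to $\sum e$, because $E\setminus U$ is negligible. For large $i$, the function $P$ is nonzero on $Z_i$ and has $O(\deg P\cdot\deg Z_i)$ zeros, with a constant independent of $m$. So the other places contribute $O(\deg P/m)\deg Z_i$. Now let $m\to\infty$.
\end{proof}

\subsection{Reaching a general point}
Let $\sF\leadsto\sF'$ be an arrow in \eqref{eq:arrows}. After a finite cover, the variation $V_\var$ of $\sF$ extends over a dense open subset of $\sF'$. Let $Y'$ be the total space of its bundle $F^1$ there.

\begin{theorem}\label{thm:reach}
Let $M\subset Y'$ be a proper closed subset.
\begin{itemize}
\item[(a)] If $W_i$ is a generic sequence of components over $\sF$, then for large $i$ the closure of $W_i$ contains a transverse pair in $Y'\setminus M$.
\item[(b)] Lemma \ref{lem:generic} applies to $\sF$. If $M$ is invariant under scaling, then the conclusion of {\rm(a)} holds for all components not contained in a certain proper closed subset of $\sF$.
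\end{itemize}
\end{theorem}
\begin{proof}
We first check that a general point of $Y$ is transverse when $\sF=\sS$. Let $R$ be the Jacobian ring of the Fermat surface. A vector of $F^1$ gives a functional on $R_{2d-4}$, and $\bar\nabla v$ is the resulting form $(G,G')\mapsto xyzw\,GG'$ on $R_{d-4}$. The ideal $xyzwR$ is isomorphic to the cohomology of $(\PP^{d-3})^4$. So hard Lefschetz provides a functional for which this form is nondegenerate. Treating the arrows in the order listed, we may always assume that a general point of $Y$ is transverse.

\smallskip\noindent{\it Step 1: reduction to curves.}
Write $\sF=\sA\times\sI$ and $\sF'=\sA'\times\sI$. All our data are defined over a countable algebraically closed field $k$. Choose a $k$-generic point $a_0\in\sA'$, and a smooth curve $C\to\sA$ through $a_0$ and through a $k$-generic point of $\sA$. For large $i$ the component $W_i$ contains a transverse pair, so it is generically finite over $\sA$. Let $Z_i$ be a component of its pullback which dominates $C$.

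These curves form a generic sequence. Otherwise, for a $k$-generic $a\in C$, infinitely many of the fibres $Z_{i,a}$ would fail to be dense in $Y_a$. Their closure is defined over $\overline{k(a)}$, and it would spread out to a proper closed subset containing infinitely many $W_i$.

Choose a model $\bar\Sigma\to\bar C\times\PP^p$ of a finite cover of $C\times\sI$ as in \S\ref{sec:estimate}, where $\PP^p$ compactifies $\sI$. Let $\Phi\subset\bar\Sigma$ be the fibre over $a_0$.

\smallskip\noindent{\it Step 2: the divisors at infinity.}
Let $D_0$ be a prime divisor which maps into $\PP^p\setminus\sI$ and either dominates $\bar C$ or lies in $\Phi$. We claim that $D_0\cdot Z_i=o(\deg Z_i)$.

Consider the orders along $D_0$ of the coefficients of the equation, as a function of the exponent. On the monomials which are not interior, it is bounded below by the convex function $\ord(\epsilon)\max(0,\mu-\text{weight})$, or by $0$ if there is no splitting. On some interior monomial it is smaller than this bound. So its lower convex hull has an interior vertex $G$.

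Take a disc transversal to $D_0$. After a base change and a rescaling of the variables, the equation becomes $f_\tau=G+O(\tau)$. The complements $\PP^3\setminus X_\tau$ specialize to $T$. This gives a morphism of mixed Hodge structures
$$H^3_{\lim}(\PP^3\setminus X_\tau)\longrightarrow H^3(T)=\QQ(-3),$$
which is nonzero on $G\,dx\,dy\,dz/(xyzf_\tau)$. So the limit of $H^2(X_\tau)$ has a part of weight four, that is, $N_0^2\neq0$.

At a place of $Z_i$ over $D_0$, the flat section $v$ is killed by some $N=\sum k_jN_j$ with all $k_j>0$. Thus $v\in W_2(N)$. Each $N_j$ lowers the weight filtration of $N$ by two \cite{CK82}, so $N_0^2v=0$ along the whole branch. Therefore $D_0$ and $E_0=\{v\in Y|_{D_0}:N_0^2v=0\}$ have the same order at every place. The image of $N_0^2$ is killed by all the $N_j$ and is orthogonal to $E_0$. So every irreducible subvariety of $E_0$ is thin. The claim follows from Proposition \ref{prop:thin}, by induction on dimension.

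A suitable positive combination of $\Phi$ and these divisors is big. Since the sequence is generic, it follows that
\begin{equation}\label{eq:positive}
\Phi\cdot Z_i\geq c\deg Z_i\qquad\text{for some $c>0$ and all large $i$.}
\end{equation}

\smallskip\noindent{\it Step 3: special points of the fibre.}
Let $E\subset Y|_\Phi$ be irreducible and not at infinity, and let $\Sigma\subset\sI$ be the closure of its image. Suppose that $\Sigma\neq\sI$. Let $X_0$ be the surface over a general point of $\Sigma$, taken here without resolution.

The specialization map from $H^2(X_0)$ to the limit of $V_\var$ is flat along the image of $E$. It respects Hodge filtrations, and its image $\UU_1$ lies in $\UU$. The holomorphic two-forms on a resolution of $X_0$ lift to $F^2H^2(X_0)$. Their images in $\UU_1$ are independent, because specialization preserves the positive form $\int\omega\wedge\bar\omega$. Vectors of $F^1$ are orthogonal to these images, which depend only on the point of $\Sigma$. By Lemma \ref{lem:codim}, the number of these conditions exceeds $\dim\Sigma$. So $E\to\UU_1^\vee$ is not a submersion, and $E$ is thin.

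If $\Sigma=\sI$, then $E$ lies over a component $\Phi_0$ of $\Phi$ which dominates $\sI$, and the local monodromy there is trivial. The variety $Y_0=Y|_{\Phi_0}$ has dimension $\dim V_\var$. So $E$ is thin, unless $E=Y_0$ and a general point of $Y_0$ is transverse. By induction on dimension, every closed subset of $Y|_\Phi$ which contains no such $Y_0$ is negligible.

\smallskip\noindent{\it Step 4: conclusion.}
By \eqref{eq:positive}, some $Y_0$ with transverse general point exists. For each of them choose an affine open set $U\subset Y$ which meets $Y_0$, and does so only in transverse points of $Y'\setminus M$. We may assume that $U$ carries an equation $t$ of $Y_0$ and a flat vector field $\xi$ with $\xi t=1$.

At a place of $Z_i$ centred in $Y_0\setminus U$, one of the generators $\psi$ of $\cO(U)$ has a pole. From $\theta\psi=(\xi\psi)\,\theta t$ we get $\ord t<-\ord\xi\psi$. So the order of $Y_0$ is bounded by a constant times the order of $Y\setminus U$. As $Y_0\setminus U$ is negligible, such places contribute $o(\deg Z_i)$ to $\Phi\cdot Z_i$. By \eqref{eq:positive}, some place is centred in one of the sets $Y_0\cap U$. This proves (a).

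Part (b) follows from (a) and Lemma \ref{lem:generic}, once the period map of $\sF$ has rank greater than $p$. For $\sS$ this is the local Torelli theorem. The arrow $\sS\leadsto\sS_{ij}$ then gives a transverse pair, so the period map of $\sS_{ij}$ has rank at least $p$. Each of $\sS_E$, $\sN$ and $\sS_L$ specializes to $\sS_{ij}$ and smooths one of its nodes. The class of that node ceases to be a Hodge class, so the period images of these families are strictly larger.
\end{proof}

\section{Moving inside a component}

In this section we use a K3 surface to change the class of a pair, and we reduce all components to finitely many initial data.

\subsection{Moves}\label{sec:moves}
A {\it state} is a component over $\sS_E$ which contains regular pairs. Its leaves lie on a unique component over $\sS$, which is said to {\it carry} the state. We write
$$v=r+u,\qquad r\in E_6^\vee,\quad u\perp E_6 .$$
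We always assume $r\neq0$, and we let $g$ be the largest integer dividing $r$ in $E_6^\vee$. The underlying subvariety $W\subset\sS_E$ depends only on $u$. We call $(W,u,g)$ the {\it datum} of the state. We need three classical results.

\begin{enumerate}
\item There is $n_0$ such that, for each coset $c\in E_6^\vee/E_6$, every $n\geq n_0$ with $n\equiv|c|^2\bmod2$ is the norm of a vector in $c$ which is primitive in $E_6^\vee$. This is Tartakowsky's theorem \cite[Chapter 11]{Ca78}. The local conditions hold because $E_6$ splits off a hyperbolic plane at every prime.
\item (Eichler's criterion \cite[Proposition 3.3]{GHS09}.) Let $\Lambda_0$ be an even lattice of signature $(2,m)$ containing two orthogonal hyperbolic planes. Let $\cD$ be a connected component of $\{\omega\in\Lambda_0\otimes\CC:\omega^2=0,\ \omega\cdot\bar\omega>0\}$. Let $\Gamma_0$ be the group of isometries preserving $\cD$ and acting trivially on $\Lambda_0^\vee/\Lambda_0$. Then two primitive vectors of $\Lambda_0^\vee$ are $\Gamma_0$-equivalent if they have the same square and the same class modulo $\Lambda_0$.
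\item The singularity $f_0=x^4+y^3+xz^2$ is the triangle singularity $Q_{10}$. Its Milnor lattice is $\Lambda_0=E_6\oplus U^{\oplus2}$, where $U$ is the hyperbolic plane, and its monodromy group is $\Gamma_0$ \cite{Eb87}. Consider the base of its semiuniversal deformation by monomials of lower weight. The period map identifies the locus of ADE fibres with the quotient by $\Gamma_0$ of the complement in $\cD$ of a locally finite union of hyperplanes \cite{Lo84,Lo03}.
\end{enumerate}

\begin{proposition}\label{prop:move}
There is a proper closed subset $B_N\subset\sN$ with the following property. Let $(X,v)$ be regular in $\sN$, with $X\notin B_N$, and let $\delta$ be the class of the node. Put $g'=\gcd(g,v\cdot\delta)$, and choose $u'\in u+g'\ZZ\delta$ with $|v|^2-|u'|^2\geq n_0g'^2$. Then there is $r'\in r+g'E_6$, with $r'/g'$ primitive, such that the leaves of $(X,v)$ and $(X,r'+u')$ lie on the same component over $\sS$.
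\end{proposition}
\begin{proof}
The difference $|u'|^2-|u|^2$ is divisible by $2g'^2$. By (1) we can choose $r'$ so that $v'=r'+u'$ has the same norm as $v$. The classes $v$ and $v'$ have the same Hodge locus in $\sN$.

Apply Theorem \ref{thm:reach}(b) to $\tilde\sS_N\leadsto\sS_N^0$. For a suitable $B_N$, we can move along this common locus to a transverse pair on $X^-\cup X^+$. Both the $E_6$ point and the node lie on $X^-$. Let $v^-,v'^-\in\Lambda_0^\vee$ be the restrictions of $v,v'$. Their components in $V^+$ agree, and $v'^--v^-\in g'\Lambda_0$. Both vectors pair with $E_6\oplus\ZZ\delta$ onto $g'\ZZ$, so their divisibilities divide $g'$. It follows that the divisibilities are equal, and that the corresponding primitive vectors are congruent modulo $\Lambda_0$. By (2), $\gamma v'^-=v^-$ for some $\gamma\in\Gamma_0$.

Let $\omega$ be the period of $X^-$. Both $\omega$ and $\gamma\omega$ lie on the connected hypersurface $\cD\cap(v^-)^\perp$ and outside the hyperplanes in (3). Join them by a path with the same properties. It lifts to a loop in the space of all polynomials $f_-$, since this space is a bundle of affine spaces over the semiuniversal base. Keep $X^+$ fixed. Along this loop $v$ is a Hodge class, and it is regular because the period map of $X^-$ is a submersion after simultaneous resolution. So the leaves in the splitting (I) of $\sS$ fit together along the loop into a connected manifold. The monodromy of the loop takes $v$ to $v'$, up to the Weyl group of the singular points, which does not affect the component.
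\end{proof}

Smoothing the node in $(X,v)$ and $(X,v')$ gives two states, carried by the same component. We call the passage from one to the other a {\it move}. A move adds any chosen multiple of $g'\delta$ to $u$ and replaces $g$ by $g'$. Its effect on the datum does not depend on $r$. So a fixed finite sequence of moves can be performed on every state with a given datum and with $|v|$ large enough.

\subsection{Reduction to finitely many data}

\begin{proposition}\label{prop:finite}
Let $B_E\subset\sS_E$ be a proper closed subset. There are a proper closed subset $B_E'\subset\sS_E$ and a finite set $\cF$ of data $(W,u,g)$ with $W\not\subset B_E$, such that the following holds. Suppose that a component with primitive class carries a state which is not contained in $B'_E$ and has $|r|^2\geq n_0g^2$. Then it carries a state with datum in $\cF$ whose value of $g$ is no larger.
\end{proposition}
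\begin{proof}
We may assume that $B_E$ contains the set $B_0$ of Lemma \ref{lem:generic}. By Lemma \ref{lem:slice} there is a proper closed set $B_N'\supset B_N$ such that no leaf of a regular pair over $\sN\setminus B'_N$ is contained in $B_E$. Call such a pair a {\it good node} of the state it determines. Call a state {\it admissible} if $|r|^2\geq n_0g^2$ and it has a good node with $v\cdot\delta\neq0$. Theorem \ref{thm:reach}(b) gives $B'_E$ such that the given state is admissible.

Among the admissible states carried by the component, choose one for which $(g,|u|)$ is lexicographically minimal. A move at a good node preserves admissibility if it keeps $v\cdot\delta$ nonzero and does not increase $|u|$. It can change $v\cdot\delta$ by any multiple of $2g'$. By minimality,
\begin{equation}\label{eq:small}
(u/g)\cdot\delta\in\{0,\pm1,\pm2\}\qquad\text{at every good node.}
\end{equation}

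Suppose that \eqref{eq:small} holds for states with infinitely many distinct $W$. If the squares of the vectors $u/g$ take infinitely many values, then a subsequence is generic by Lemma \ref{lem:generic}. This contradicts Theorem \ref{thm:reach}(a), since \eqref{eq:small} is a proper closed condition. Otherwise $(u\cdot\delta)^2/u^2$ takes only finitely many values at good nodes, which contradicts Theorem \ref{thm:reach}(b).

So only finitely many $W$ occur. Each of them determines $u$ up to a scalar, by Lemma \ref{lem:generic}. Admissibility and \eqref{eq:small} leave finitely many possibilities for $u/g$. Since $3r/g\in V$, the denominator of $v/g$ is bounded. As $v$ is primitive, $g$ is bounded as well.
\end{proof}

\section{Proof of Theorem 1}

We first describe the leaves near a reducible surface. We then show that every datum outside a closed set can be brought to such a leaf by moves.

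\subsection{Adding a plane}\label{sec:plane}
Write $f=f'+tc$, where $f'$ has degree $d-1$ and $c$ is homogeneous of degree $d$. Assume that the surface $X'=\{f'=0\}$ meets the plane $H=\{w=0\}$ in a smooth curve $\Gamma$, and that $c$ cuts $\Gamma$ in $n=d(d-1)$ distinct points $p_j$. As $t\to0$ the surface degenerates, after a small resolution, to $X'\cup_\Gamma\tilde H$. Here $\tilde H$ is the blow-up of $H$ at the $p_j$, with exceptional curves $e_j$.

Let $V'\subset V$ be the image of $H_2(X'\setminus\Gamma)$. It contains the isotropic sublattice $V_\Gamma\cong H_1(\Gamma)$ of tubes over cycles of $\Gamma$. By Mayer--Vietoris, a class $v\in V^\vee$ orthogonal to $V_\Gamma$ is represented by
$$L=\Big(L',\ \sum a_je_j\Big),\qquad L'\in H^2(X',\ZZ),\quad L'\cdot h=\sum a_j .$$
The vector $a=(a_j)$ is unique modulo $(1,\dots,1)$. We have
\begin{equation}\label{eq:invariants}
L\cdot h=L'\cdot h=\sum a_j,\qquad L^2=L'^2-\sum a_j^2 .
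\end{equation}
Let $v'$ be the class of $L'$ modulo $h$. Let $P_\Gamma\subset\Gamma^n$ be the variety of ordered divisors in $|\cO_\Gamma(d)|$, and define
$$\sigma_a:P_\Gamma\to\Pic(\Gamma),\qquad (p_j)\mapsto\cO_\Gamma\Big(\sum a_jp_j\Big).$$

The $p$ equations of the Hodge locus of $v$ extend holomorphically to $t=0$. There they say that $v'$ is a Hodge class and that $\sigma_a(p_1,\dots,p_n)=L'|_\Gamma$ (see \cite{Car80,GH85,CHM88}). We call a solution a {\it regular boundary point} of type $a$ if $(X',v')$ is regular and $\sigma_a$ is a submersion at $(p_j)$. At such a point the equations are independent on $t=0$. So the point has a smooth leaf, transversal to $t=0$, and it determines a component over $\sS$. This component is locally constant on the space of regular boundary points.

\begin{lemma}\label{lem:fibre}
Suppose that no entry of $a$ occurs more than $d-1$ times. Then $\sigma_a$ maps the irreducible variety $P_\Gamma$ onto a connected component of $\Pic(\Gamma)$. If the differences $a_i-a_j$ have no common factor, its general fibre is irreducible.
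\end{lemma}
\begin{proof}
Let $J$ be the Jacobian of $\Gamma$, of dimension $\gamma=\binom{d-2}{2}$. Consider $\Gamma^n\to J\times J$, given by $(\sum p_j,\sum a_jp_j)$. At a critical point there are differentials $(\omega,\omega')\neq0$ such that $\omega+a_j\omega'$ vanishes at $p_j$ for all $j$. So the critical locus has dimension at most $\max(2\gamma-1,\gamma+d-2)\leq n-2$. Hence the map is surjective, and its Stein factorization is \'etale by purity. If the differences have no common factor, the map is onto on $H_1$, and so all its fibres are connected.

The variety $P_\Gamma$ is irreducible by the uniform position theorem. It is a local complete intersection of dimension $n-\gamma$ whose singular locus has dimension less than $\gamma$, so it is normal. A general fibre of $\sigma_a$ is therefore normal, and it is irreducible if it is connected.
\end{proof}

\subsection{A family with $d$ lines}
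Fix a general point $X^-\cup X^+$ of $\sS_L^0$. Keeping $X^-$ fixed, let $\sQ$ be the family of all $X^+$ in the splitting (II) of $\sS_E$. Their equations are
$$\alpha x^{d-2}+b+tc ,$$
where $b,c$ are homogeneous of degrees $d-1,d$, and $\alpha$ and $b(0,y,z)$ are fixed. Let $\sQ_0\subset\sQ$ be the subfamily in which $c=\ell_1\cdots\ell_d$ is fixed too. The degeneration $t\to0$ takes place along $\Gamma=\{b=0\}$, away from $o$. So the description in \S\ref{sec:plane} holds uniformly for small $\epsilon$, including $\epsilon=0$.

Let $\Lambda\subset V\cap V^+$ be the lattice spanned by the vanishing cycles of the one-nodal members of $\sQ_0$, transported along all paths in $\sQ_0$. Fix distinct integers $\alpha_i$ with sum zero, and put
$$\lambda=\sum\alpha_i[\ell_i].$$
This is a Hodge class on all of $\sQ_0$, and it is orthogonal to $V_\Gamma$. Its type $a^0$ has entries $-\alpha_i$, each repeated $d-1$ times.

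\begin{lemma}\label{lem:lines}
{\rm(a)} The class $\lambda$ is regular in $\sQ$ at every member of $\sQ_0$ which is smooth away from $o$. At a one-nodal member it is regular in the nodal divisor of $\sQ$. At a general member with $t=0$, the map $\sigma_{a^0}$ is a submersion.

{\rm(b)} We have $V=\Lambda+V'$ and $V_\Gamma\subset\Lambda$, and the map $\Lambda\to V_\Gamma^\vee$ is surjective.
\end{lemma}
\begin{proof}
(a) The two-forms of $X^+$ are the forms \eqref{eq:forms} with $G=xyzG_0$, where $G_0$ is homogeneous of degree $d-4$. Let $q_{ij}=\ell_i\cap\ell_j$. Deform $c$ in the direction $\kappa^2c/(\ell_i\ell_j)$, with $\kappa$ linear. Only the lines $\ell_i$ and $\ell_j$ are obstructed. Their obstructions, paired with $\omega_G$, are opposite residues at $q_{ij}$. So, up to a nonzero constant,
$$\langle\bar\nabla\lambda,\omega_G\rangle=(\alpha_i-\alpha_j)\,\frac{\kappa^2G_0}{b}(q_{ij}).$$
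By the residue theorem on the lines, the same expression gives the derivative of $\sigma_{a^0}$ at $t=0$. At a one-nodal member, take $\kappa$ vanishing at the node. The deformation is then tangent to the nodal divisor, and we have to discard at most one of the points $q_{ij}$. A form of degree $d-4$ vanishing at all the remaining points contains every $\ell_i$, so it is zero. This proves (a).

(b) The sequence of the pair $(X,X'\setminus\Gamma)$ embeds $V/V'$ in $H_2(\tilde H,\Gamma)$. The kernel of the further map to $H_2(H,\Gamma)$ consists of the classes $\sum a_je_j$ with $\sum a_j=0$. For small $t$, the family $\sQ_0$ has a nodal member near each curve $\Gamma$ which is tangent to some $\ell_i$ or passes through some $q_{ij}$. Two points $p_k,p_l$ collide there, and the vanishing cycle is $e_k-e_l$ modulo $V'$. These cycles generate the kernel.

There are also nodal members near each one-nodal $\Gamma$. The local equation is $w^2+(x_1x_2-s)w+t=0$, with nodes at $s^2=4t$. The vanishing cycle is the union of a thimble in $X'$ and a thimble in $H$. The thimbles of the polynomial $b(1,y,z)$ generate $H_2(\CC^2,\Gamma\cap\CC^2)$, which maps onto $H_2(H,\Gamma)$. Hence $V=\Lambda+V'$, and $\Lambda$ maps onto $H_1(\Gamma)=V_\Gamma^\vee$. Finally, the monodromy around $t=0$ preserves $\Lambda$ and adds to each class the tube over its image in $H_1(\Gamma)$. So $V_\Gamma\subset\Lambda$.
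\end{proof}

\subsection{Reaching the boundary}

\begin{proposition}\label{prop:boundary}
Let $B'\subset U_{d-1}$ be a proper closed subset. There is a proper closed subset $B_E\subset\sS_E$ such that, for each datum $(W,u,g)$ with $W\not\subset B_E$, there is a vector $a$ with the following properties.
\begin{itemize}
\item[(a)] No entry of $a$ occurs more than $d-1$ times.
\item[(b)] Suppose that a component carries a state with this datum, and that its class is primitive of sufficiently large norm. Then it has a regular boundary point of type $a$ with $v'$ primitive and $X'\in U_{d-1}\setminus B'$.
\end{itemize}
For finitely many data with $g=1$ and the same degree, one can take the same $a$, and the differences $a_i-a_j$ can be taken to have no common factor.
\end{proposition}
\begin{proof}
We construct a finite sequence of moves which depends only on the datum. Let $g_0$ be the initial value of $g$.

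\smallskip\noindent{\it Step 1: adding a large multiple of $\lambda$.}
By Theorem \ref{thm:reach}(b), we can choose $B_E$ so that $W$ contains a component $W_L$ over $\sS_L$ which has transverse pairs over every $\sS_{ij}$ and over $\sS_L^0$. These pairs can be required to avoid any proper closed subsets fixed in advance.

At the pair over $\sS_{ij}$, we have $[\ell_i]-[\ell_j]=\sum\pm\delta_l$, where the $\delta_l$ are the classes of the $d-1$ nodes. Indeed, the two lines belong to opposite rulings at each node, and both sides have square $-2(d-1)$. After adding any combination of the $\delta_l$ to $v$, the leaf in each branch of $\sN$ is still transversal to $\sS_{ij}$. By Lemma \ref{lem:slice}, we may assume that none of these leaves lies in $B_N$. So we can perform moves at all the $\delta_l$, and they do not change $W_L$. In this way we add $kg_0\lambda$ to $u$, for any integer $k$.

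Now go along $W_L$ to the pair $X^-\cup X^+$ over $\sS^0_L$. We require $X^-$ to be general in two respects. First, the closure of $B_N$ has codimension at least two in the divisor $\epsilon=0$, and we ask that it have codimension at least two in $\sQ$. Second, consider the surfaces $X'$ of degree $d-1$ with $\epsilon=0$ and an $E_6$ point. We ask that the conclusion of Lemma \ref{lem:slice}, for the closure of $B'$, hold at $(X^-,b)$ for general $b$.

The class in $V^+$ is now $kg_0\lambda+\beta$, with $\beta$ independent of $k$. Fix a path in $\sQ_0$, possibly ending at a one-nodal member or, if $\beta\perp V_\Gamma$, at $t=0$. By Lemma \ref{lem:lines}(a) and the implicit function theorem, for large $k$ the leaf of $kg_0\lambda+\beta$ in $\sQ$ follows this path, as a small deformation of the leaf of $\lambda$. It is regular in the same sense as $\lambda$, including at the end point. The class in $V^-$ stays transverse throughout.

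\smallskip\noindent{\it Step 2: moves in $\Lambda$.}
Choose paths to one-nodal members $y_1,\dots,y_s$ of $\sQ_0$ whose vanishing cycles $\delta_1,\dots,\delta_s$ generate $\Lambda$. In the nodal divisor at $y_j$, take a slice transversal to the leaf of $\lambda$ and not contained in the closure of $B_N$. With $\lambda^{0,2}$ as a coordinate on the slice, our leaf meets it at the point $-\beta^{0,2}/(kg_0)+O(k^{-2})$. Let $P_j$ be the leading form of a nonzero function on the slice which vanishes on the closure of $B_N$. We regard $P_j$ as a homogeneous polynomial in $\beta$, depending only on $\beta^{0,2}$ at $y_j$. If $P_j(\beta)\neq0$ and $k$ is large, we can perform a move at $\delta_j$.

Apply Lemma \ref{lem:mono} to the linear system $\sQ_0$, and let $V_\var\subset\Lambda_\QQ$ be its variable part. The projection of $\beta$ to $V_\var$ is a Hodge class, and it is nonzero by transversality. So its monodromy orbit is dense in a smooth affine quadric. After going around a suitable loop in $\sQ_0$, we may therefore assume that all $P_j(\beta)\neq0$. Perform at each $\delta_j$ the move which adds zero. Then $g$ divides $v\cdot\Lambda$. By Lemma \ref{lem:lines}(b), the coset $\beta+g\Lambda$ meets $V_\Gamma^\perp$.

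Repeat the list, putting $\delta_{s+j}=\delta_j$ and $P_{s+j}=P_j$. For $m\in\ZZ^{2s}$ put $\beta_j=\beta+g\sum_{i<j}m_i\delta_i$. The vectors $m$ with $\beta_{2s+1}\perp V_\Gamma$ form a coset of a lattice. We claim that none of the polynomials $P_j(\beta_j)$ vanishes identically on this coset. For $j\leq s$, we can arrange $\beta_j=\beta$. For $j>s$, we can make $\beta_j$ equal to any element of $(\beta+g\Lambda)\cap V_\Gamma^\perp$. It then suffices to note that $(V_\var\cap V_\Gamma^\perp)\otimes\CC$ maps onto $H^{0,2}(X^+)$. This holds because $V_\Gamma\subset V_\var$ is real and isotropic, so that its complexification meets $F^2$ in zero.

We choose $m$ so that all $P_j(\beta_j)$ are nonzero. Then we take $k$ large and perform the corresponding moves.

\smallskip\noindent{\it Step 3: the boundary point.}
The resulting class is orthogonal to $V_\Gamma$. Its type is $a=kg_0a^0+a^1$, with $a^1$ independent of $k$, so (a) holds. By Step 1, its leaf reaches $t=0$ at a point where $\sigma_a$ is a submersion. The leaf of $v'$ in degree $d-1$ contains $(X^-,b)$ for general $b$, and it is transversal there to the locus where $\epsilon=0$ and the $E_6$ point persists. So it is not contained in $B'$. We obtain nearby regular boundary points with $X'\in U_{d-1}\setminus B'$.

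A prime dividing $v'$ divides $v\cdot V'$. Since $E_6\subset V'$, it divides $g$, and hence $v\cdot\Lambda$. By Lemma \ref{lem:lines}(b) it divides $v$. So $v'$ is primitive, which proves (b).

Suppose finally that $g_0=1$. Since $V=\Lambda+V'$, every $a^1$ whose sum has the correct class modulo $d$ arises from some $m$. The conditions $P_j(\beta_j)\neq0$ can be met for all such $a^1$ outside a proper closed subset. So for finitely many data we can choose a common $a^1$, such that the differences of its entries on $\ell_1$ have no common factor. We then choose a common $k$.
\end{proof}

\subsection{The induction}

\noindent{\bf Proof of Theorem \ref{thm:pairs}}.
Assume the theorem in degree $d-1$, with exceptional set $B'$. Let $B_E$ be given by Proposition \ref{prop:boundary}, and let $B'_E$ and $\cF$ be given by Proposition \ref{prop:finite}. Choose the vectors $a$ for the data in $\cF$, using a common one for all data with $g=1$ and a given degree.

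For each of these finitely many $a$, we fix a reference surface of degree $d-1$. Regular pairs exist over the family $\sS_E$ in that degree, by Theorem \ref{thm:reach} or, for quartics, by the local Torelli theorem. By Green's argument there is a regular pair $(X_1,L_1)$ with $L_1\cdot h=\sum a_j$, where $X_1$ avoids any given proper closed subset. Let $u_1$ be the projection of $L_1$ orthogonal to $h$ and $E_6$.

We can take the plane at infinity to be very general. Then the Jacobian of $\Gamma$ is simple, and no nonzero multiple of $u_1$ restricts trivially to $\Gamma$, because a general pencil of plane sections has irreducible members. So the restrictions to $\Gamma$ of the integral classes $L_1+mu_1$, with $m\geq0$, are Zariski dense in their component of $\Pic(\Gamma)$. Replacing $L_1$ by one of them and using Lemmas \ref{lem:slice} and \ref{lem:fibre}, we can arrange the following.
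\begin{itemize}
\item[(i)] No class in $L_1+E_6$ has its leaf contained in $B'$.
\item[(ii)] A general point of each irreducible component of $\sigma_a^{-1}(L_1|_\Gamma)$ gives a regular boundary point whose leaf over $\sS_E$ is not contained in $B'_E$.
\item[(iii)] This fibre is irreducible if $a$ belongs to a datum with $g=1$.
\end{itemize}

Apply Theorem \ref{thm:reach}(b) to $\sS\leadsto\sS_E$. Take for $M$ the set where $X\in B'_E$, or where $r$ is proportional to a nonzero vector of $E_6^\vee$ of norm less than $n_0$. We obtain a proper closed subset $B\subset U_d$ such that Proposition \ref{prop:finite} applies to every component $Z\not\subset B$ with primitive class. There are only finitely many components of bounded norm. After enlarging $B$, we may therefore assume that $|v|$ is as large as we need.

By Propositions \ref{prop:finite} and \ref{prop:boundary}, $Z$ has a regular boundary point of one of our types $a$. It lies over a component $Z'\not\subset B'$ of degree $d-1$, with primitive class $v'$. By \eqref{eq:invariants} the norm of $v'$ is large. By (1) of \S\ref{sec:moves}, there is a class $v_1'$ in $L_1+E_6$ of the same norm whose projection $r_1\in E_6^\vee$ is primitive. By (i) and the induction hypothesis, the leaf of $(X_1,v'_1)$ lies on $Z'$.

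The solutions of $\sigma_a(p_1,\dots,p_n)=L'|_\Gamma$ form a proper family over $Z'$, wherever $\Gamma$ is smooth. The irreducible component containing our boundary point dominates $Z'$. By properness and dimension, its closure contains a whole irreducible component of the fibre over $(X_1,v'_1)$. By (ii), $Z$ carries a state outside $B'_E$ with $r=r_1$, and so with $g=1$. Proposition \ref{prop:finite} now shows that $Z$ carries a state whose datum lies in $\cF$ and has $g=1$.

Repeat the argument with this state. The type $a$ now depends only on the degree of $v$. By \eqref{eq:invariants}, we can take $v'_1$ to depend only on the degree and the norm of $v$. By (iii), $Z$ is the component determined by a general point of the irreducible fibre over $(X_1,v_1')$. Thus $Z$ depends only on the degree and the norm of $v$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:main}}.
A saturated lattice of type $(e,\Delta)$ gives a primitive class $v\in V^\vee$ of degree $e$ and norm $\Delta/d$, and conversely. So Theorem \ref{thm:pairs} gives the irreducibility, and Lemma \ref{lem:generic} gives the codimension. The components contained in $B$ are defined over $\overline\QQ$. We may therefore replace $B$ by the union of the finitely many Galois conjugates of the closure of their union.

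For existence, choose a regular pair of degree $e$ over $\sS_E$, at a point where Lemma \ref{lem:slice} applies to $B$. Replace $r$ by a primitive vector in the same coset of $E_6$. By (1) of \S\ref{sec:moves}, this produces primitive classes with every large $\Delta\equiv e^2-d^2e\bmod2d$. Their leaves are not contained in $B$. \qed

\end{document}
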